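\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\l}{\lambda}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathcal{R}}
\DeclareMathOperator{\dev}{dev}

\title{Exact values for unbalanced Zarankiewicz numbers\\ in a polynomial range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Zarankiewicz number $Z_{2,\l+1}(m,n)$ is the largest number of edges in a bipartite graph with parts of sizes $m$ and $n$ in which any two vertices of the first part have at most $\l$ common neighbours. Chen, Horsley and Mammoliti found its exact value for large $m$ and almost all $n$ of order $\l m^2$. We extend their formulae to almost all $n \geq \l m^{2-c}$, where $c>0$ is an absolute constant. The main step is a theorem on decomposing nearly complete multigraphs into copies of $K_k$ that requires the number of vertices to be only polynomial in $k$. In particular, it gives a polynomial bound in Wilson's theorem: there is an absolute constant $C$ such that an $(m,k,\l)$-design exists whenever $m \geq k^C$ and the divisibility conditions hold.
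\end{abstract}

\section{Introduction}\label{S:intro}

Let $Z_{s,t}(m,n)$ denote the greatest number of edges in a bipartite graph, with parts of sizes $m$ and $n$, in which no $s$ vertices of the first part have $t$ common neighbours. Determining these numbers is the problem of Zarankiewicz. We consider the case $s=2$ and write $t=\l+1$.

\v{C}ul\'{\i}k \cite{Cul} showed that $Z_{2,\l+1}(m,n)=\l\binom{m}{2}+n$ for $n \geq \l\binom{m}{2}$. For smaller $n$ there are two families of upper bounds. Given an integer $k \geq 2$, define $\alpha \in \{0,\ldots,k-2\}$ and $\beta \in \{0,\ldots,k-1\}$ by
\[\alpha \equiv \l(m-1) \pmod{k-1}, \qquad \beta \equiv -\l(m-1) \pmod{k},\]
and put
\begin{align*}
A^k_\l(m,n) &= \tfrac{k+1}{2}n+\tfrac{\l}{k}\tbinom{m}{2},\\
B^k_\l(m,n) &= \tfrac{\l(m-1)-\alpha}{k-1}m+\tfrac{k+1}{k^2-1-\alpha}\left(n\tbinom{k}{2}-\l\tbinom{m}{2}+\tfrac{\alpha k}{k+1}m\right).
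\end{align*}
Roman \cite{Rom} proved the first of the following inequalities, and Chen, Horsley and Mammoliti \cite[Theorem~1.1]{CHM} proved the second. For all positive integers $\l$, $m$, $n$ and all $k \geq 2$,
\begin{equation}\label{E:upper}
Z_{2,\l+1}(m,n) \leq A^k_\l(m,n) \qquad\text{and}\qquad Z_{2,\l+1}(m,n) \leq B^k_\l(m,n).
\end{equation}
The relevant value of $k$ is about $m\sqrt{\l/n}$.

The main theorem of \cite{CHM} says that, if $k$ is fixed and $m$ exceeds an unspecified threshold $M(k)$, then the floor of the best of these bounds is attained outside a few short intervals of values of $n$. This determines almost all the numbers $Z_{2,\l+1}(m,n)$ with $n \geq \epsilon\l m^2$, for fixed $\epsilon>0$ and large $m$. Our main result is that the threshold can be taken to be polynomial in $k$.

\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that the following hold for all positive integers $k$, $\l$, $m$ and $n$ with $k \geq 2$ and $m \geq k^C$.
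\begin{itemize}
\item[\textup{(i)}] $Z_{2,\l+1}(m,n)=\lfloor A^k_\l(m,n) \rfloor$ if
\[\frac{\l\binom{m}{2}+\beta m}{\binom{k+1}{2}}+4\left(\tfrac{k^2}{\l}+1\right) \leq n \leq \frac{\l\binom{m}{2}-\frac{\alpha k}{k+1}m}{\binom{k}{2}}-4\left(\tfrac{k(k-1)}{\l}+1\right).\]
\item[\textup{(ii)}] $Z_{2,\l+1}(m,n)=\lfloor B^k_\l(m,n) \rfloor$ if $\alpha \neq 0$ and
\[\frac{\l\binom{m}{2}-\frac{\alpha k}{k+1}m}{\binom{k}{2}}+4(k-1)(k-2) \leq n \leq \frac{\l\binom{m}{2}+(k-1-\alpha)m}{\binom{k}{2}}-4(k+1)(k+2).\]
\end{itemize}
\end{theorem}

These are the intervals of \cite[Theorem~1.3]{CHM}, where part (ii) is split into two halves at $n=\l\binom{m}{2}/\binom{k}{2}$. What has changed is that $k$ may now grow like a power of $m$. The range of $n$ in which exact values are known therefore widens by a power of $m$.

\begin{corollary}\label{C:range}
There is an absolute constant $c>0$ such that, for all sufficiently large $m$ and every $\l \geq 1$, Theorem~\ref{T:main} and \v{C}ul\'{\i}k's formula give the exact value of $Z_{2,\l+1}(m,n)$ for all but $O(m^{3c/2})$ of the integers $n \geq \l m^{2-c}$. The implied constant is absolute.
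\end{corollary}

The difficulty in proving such a result lies in design theory. An \emph{$(m,k,\l)$-design} is a multiset of $k$-subsets of an $m$-set that covers each pair exactly $\l$ times. At $n=\l\binom{m}{2}/\binom{k}{2}$, Roman's bound is attained precisely when such a design exists \cite{Rei}. So we need designs, and more general clique decompositions, whose order is polynomial in the block size. Our second theorem supplies them. A multigraph is \emph{$K_k$-divisible} if its degrees are multiples of $k-1$ and its number of edges is a multiple of $\binom{k}{2}$. We write $G(xy)$ for the number of edges of $G$ joining $x$ and $y$, and define
\[\dev_\l(G)=\max_{x}\sum_{y \neq x}|G(xy)-\l|.\]

\begin{theorem}\label{T:decomp}
There is an absolute constant $C_0$ such that, for all integers $k \geq 2$, $\l \geq 1$ and $m \geq k^{C_0}$, the edges of every $K_k$-divisible multigraph $G$ of order $m$ with $\dev_\l(G) \leq m/k^{C_0}$ can be partitioned into copies of $K_k$.
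\end{theorem}

Taking $G$ to be the complete multigraph gives the following.

\begin{corollary}\label{C:wilson}
Let $k \geq 2$, $\l \geq 1$ and $m \geq k^{C_0}$. An $(m,k,\l)$-design exists if and only if $k-1$ divides $\l(m-1)$ and $k(k-1)$ divides $\l m(m-1)$.
\end{corollary}

Wilson \cite{Wil} proved Corollary~\ref{C:wilson} for $m$ sufficiently large in terms of $k$ and $\l$, and Chang \cite{Cha} obtained explicit but very large thresholds. The best threshold we know of for $\l=1$ and general $k$ is $\exp(O(k^7\log k))$, which is the graph case of a theorem of Keevash \cite{Kee2}. Decomposition theorems for dense graphs, such as those of \cite{BKLO,GKLMO}, treat $k$ as fixed; a theorem of this kind is the source of the threshold $M(k)$ in \cite{CHM}. Polynomial bounds are available for fractional decompositions \cite{BKLMO}, and for designs in which $\l$ may be a large power of $m$ \cite{KLP}. To our knowledge, no polynomial threshold valid for all $k$ was previously known in Corollary~\ref{C:wilson} when $\l=1$.

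Other recent work on exact Zarankiewicz numbers goes in different directions. Extending a result of Guy \cite{Guy}, Chen, Horsley and Mammoliti \cite{CHM2} determined $Z_{2,2}(m,n)$ for large $m$ and all $n \geq \frac{1}{6}\binom{m}{2}+\frac{m}{3}+40$, including the values in the short intervals mentioned above. Davies, Gill and Horsley \cite{DGH} generalised the bounds $B^k_\l$ to $s>2$, and Sadhu \cite{Sad} found congruence obstructions to attaining Roman's bound when $s>2$.

Our proof of Theorem~\ref{T:decomp} makes no use of a random greedy packing. We split most of the edges into small complete multipartite graphs, called cells, that are indexed by the lines of an affine geometry. A cell is so symmetric that it has a decomposition containing any one prescribed clique, and hence we may borrow a clique from each cell. We then write the sparse graph of remaining edges as a signed sum of cliques in which the negative cliques come from different cells. Several of the underlying ideas are due to others. The plan of turning a signed decomposition into a true one by local changes to an algebraic template is Keevash's \cite{Kee1}. The use of alternating $4$-cycles goes back to the theory of integral designs \cite{GraJur}, and our Lemma~\ref{L:switch} is a geometric relative of the transformers of \cite{BKLO} and the switchers of \cite{GKLMO}. Giving weights to the points of a geometry is a standard construction of Wilson, which Dukes and Ling \cite{DukLin} applied to affine spaces in order to obtain designs with many subdesigns. In deducing Theorem~\ref{T:main}, we use the edge counts and degree patterns found in \cite{CHM}.

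Section~\ref{S:prelim} sets out notation and the results we quote. Section~\ref{S:absorb} shows how to absorb a sparse multigraph using borrowed cliques, and Section~\ref{S:decomp} proves Theorem~\ref{T:decomp}. Parts (i) and (ii) of Theorem~\ref{T:main} are proved in Sections~\ref{S:A} and~\ref{S:B}, and the latter section ends with the proof of Corollary~\ref{C:range}. Section~\ref{S:conc} discusses what remains open.

\section{Preliminaries}\label{S:prelim}

Hypergraphs may have repeated edges. A hypergraph is \emph{$\l$-linear} if each pair of vertices lies in at most $\l$ edges, and \emph{linear} if it is $1$-linear. Its \emph{total degree} is the sum of the sizes of its edges. Passing to incidence graphs shows that $Z_{2,\l+1}(m,n)$ is the largest total degree of a $\l$-linear hypergraph with $m$ vertices and $n$ edges.

A \emph{signed graph} on $V$ is an integer-valued function on the $2$-subsets of $V$. It is a \emph{multigraph} if its values are nonnegative, and a \emph{graph} if they lie in $\{0,1\}$. We add and subtract signed graphs pointwise, and $xy$ denotes the graph with the single edge $\{x,y\}$. Degrees and the number of edges $|G|$ are counted with signs, so $K_k$-divisibility makes sense for signed graphs and is preserved by sums and differences. Let $K(X)$ be the complete graph on a set $X$, and for a hypergraph $H$ let $\partial H=\sum_{X \in E(H)}K(X)$. A \emph{$K_k$-decomposition} of $G$ is a $k$-uniform hypergraph $H$ with $\partial H=G$, and its edges are called \emph{blocks}. We abbreviate $X \cup \{x\}$ to $X+x$ and $X \setminus \{x\}$ to $X-x$.

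Apart from \eqref{E:upper}, we rely on four known results. Chowla, Erd\H{o}s and Straus \cite{CES} proved that there are more than $\frac13 w^{1/91}$ mutually orthogonal latin squares of order $w$ for all large $w$. A set of $k-2$ such squares is equivalent to a $K_k$-decomposition of the complete $k$-partite graph with parts of size $w$, so we have the following.

\begin{theorem}[\cite{CES}]\label{T:TD}
There is an integer $c_0 \geq 3$ such that, for all $k \geq 3$ and $w \geq k^{c_0}$, the complete $k$-partite graph with parts of size $w$ has a $K_k$-decomposition.
\end{theorem}

\begin{theorem}[Hajnal and Szemer\'edi \cite{HajSze}]\label{T:HS}
If $\ell$ divides $v$, then the vertex set of any graph of order $v$ and minimum degree at least $(1-\frac{1}{\ell})v$ can be partitioned into cliques of size $\ell$.
\end{theorem}

The next statement is the general Lov\'asz local lemma (see \cite[Lemma~5.1.1]{AloSpe}) with each event given a weight of twice its probability.

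\begin{lemma}\label{L:LLL}
Consider finitely many events, each determined by a specified nonempty subset of a finite family of independent random variables. Suppose that, for each event $E$, the probabilities of the events that share a variable with $E$, including $E$ itself, sum to at most $\frac14$. Then with positive probability none of the events occurs.
\end{lemma}

Finally, we need hypergraphs with prescribed degrees. This lemma has no hidden assumption on the number of vertices.

\begin{lemma}[{\cite[Lemma~3.5]{CHM}}]\label{L:realise}
Let $\l \geq 1$ and $\ell \geq 2$, and let $F$ be a multigraph on $V$ with multiplicities at most $\l$. Let $(r_x)_{x \in V}$ be nonnegative integers with sum $\ell n^\dag$, where $n^\dag$ is a positive integer. Put
\[r=\max_x r_x, \qquad q=1+\left\lfloor \tfrac{1}{\l}\max\{(\ell-1)r_x+\deg_F(x): r_x>0\}\right\rfloor.\]
If $n^\dag \geq 2qr$, then there is an $\ell$-uniform hypergraph $H$ on $V$ such that $\deg_H(x)=r_x$ for each $x$ and $F+\partial H$ has multiplicities at most $\l$.
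\end{lemma}

\section{Absorbing a sparse multigraph}\label{S:absorb}

Throughout this section and the next, $k \geq 3$, $h=k^3-k$, and $p$ is a prime with $h<p<2h$. Note that $h \geq 24$ and $p>8k$.

Let $W$ be a vector space over $\F_p$ with $|W|=t$, and let $I$ be a set of $h+1$ elements of $\F_p$, which we call \emph{colours}. A \emph{point} is an element $(i,\xi)$ of $I \times W$, and its colour is $i$. We regard points as lying in the affine space $\F_p \times W$. A \emph{line} is a set $\{(i,f(i)):i \in I\}$, where $f:\F_p \to W$ is an affine map, and we identify the line with $f$. There are $t^2$ lines, each point is on $t$ of them, and two points of different colours are on exactly one. Hence, on a uniformly random line, the points of any two given colours are independent and uniformly distributed.

Let $x$, $x'$ and $z$ be noncollinear points of different colours. Let $f$ be the line through $x$ and $x'$, and write $z=(i_0,f(i_0)+\delta)$. The \emph{plane} $\langle x,x',z\rangle$ is the set of points in their affine span, namely $\{(i,f(i)+\gamma\delta):i \in I,\ \gamma \in \F_p\}$. The lines it contains are the $p^2$ maps $f+\phi\delta$, where $\phi:\F_p \to \F_p$ is affine.

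Now let $V$ be a set of vertices and let $\pi:V \to I \times W$ be a surjection. The preimage of a point is its \emph{fibre}. Geometric statements about a vertex $x$ refer to the point $\pi(x)$. A $k$-subset of $V$ is \emph{aligned} if its vertices have different colours and lie on a common line. The aligned sets are the cliques that we will later be able to borrow. We first express an alternating $4$-cycle in terms of them.

\begin{lemma}\label{L:switch}
Let $a,b,a',b',z$ be vertices whose points are affinely independent. Suppose that the colour of $z$ differs from the colours of the other four, and that each of the pairs $\{a,a'\}$, $\{a,b\}$ and $\{a',b'\}$ has two different colours. Then there are $k$-uniform hypergraphs $P$ and $N$ on $V$ such that
\[ab'+a'b-ab-a'b'=\partial P-\partial N\]
and the edges of $N$ are aligned and lie on distinct lines. Each of these lines is contained in one of the planes $\langle a,a',z\rangle$, $\langle a,b,z\rangle$ and $\langle a',b',z\rangle$, and none of them is the line through $a$ and $a'$.
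\end{lemma}

\begin{proof}
If $x$ and $x'$ are vertices, and $\R$ and $\R'$ are families of $(k-1)$-sets containing neither, then
\begin{multline}\label{E:grid}
\sum_{R \in \R}\bigl(K(R+x')-K(R+x)\bigr)+\sum_{R \in \R'}\bigl(K(R+x)-K(R+x')\bigr)\\
=\sum_{y \neq x,x'}\bigl(\deg_{\R}(y)-\deg_{\R'}(y)\bigr)(x'y-xy).
\end{multline}

We apply this to families obtained as follows. Let $x$ and $x'$ be vertices of different colours in a plane $\Pi$, let $f$ be the line through them, and let $J$ be a set of $k-1$ colours that includes neither of their colours. Form a set $Y$ by choosing one vertex from the fibre of each point of $\Pi$ that is not on $f$ and has its colour in $J$. The lines of $\Pi$ through $x$, other than $f$, are the maps $f+\phi\delta$ where $\phi \neq 0$ vanishes at the colour of $x$. At any other colour these $p-1$ functions $\phi$ take each nonzero value once. So these lines partition $Y$ into a family $\R$ of $(k-1)$-sets. In the same way, the lines through $x'$ give a partition $\R'$ of $Y$. We call $(\R,\R')$ a \emph{grid} for $(x,x',\Pi,J)$. For a grid, the right side of \eqref{E:grid} is zero, and the negative terms on the left side are aligned sets on distinct lines of $\Pi$ other than $f$.

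Choose a set $J$ of $k-1$ colours that includes the colour of $z$ but not those of $a,b,a',b'$. Take a grid for $(a,a',\langle a,a',z\rangle,J)$ with $z \in Y$, and let $R_0 \in \R$ and $R_0' \in \R'$ be the sets containing $z$. Replace $z$ by $b$ in $R_0$, and by $b'$ in $R'_0$. For the modified families, the right side of \eqref{E:grid} is $ab'+a'b-ab-a'b'$. On the left side, two of the negative terms are $K(S+b)$ and $K(S'+b')$, where $S=R_0-z+a$ and $S'=R'_0-z+a'$. The other negative terms are aligned sets on distinct lines of $\langle a,a',z\rangle$, none of which contains two of $a$, $a'$ and $z$.

The set $S$ lies on the line through $a$ and $z$, and its $k-1$ colours differ from those of $z$ and $b$. So we can take a grid for $z$, $b$, the plane $\langle a,b,z\rangle$ and the colours of $S$, with $S \subseteq Y$. Then $S$ belongs to the first family of this grid, and \eqref{E:grid} becomes an expression for zero that has $K(S+b)$ as a positive term. Adding it cancels the negative term $K(S+b)$. We cancel $K(S'+b')$ in the same way, using a grid for $z$ and $b'$ in $\langle a',b',z\rangle$.

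Every remaining negative term is aligned. By affine independence, the first plane meets the second in the line through $a$ and $z$, the first meets the third in the line through $a'$ and $z$, and the second and third share only one point. Hence no line is used twice, and the line through $a$ and $a'$ is not used.
\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}\label{L:absorb}
Let $\Delta \geq 1$ be a real number with $t \geq p^{10}\Delta$. Let $L$ be a $K_k$-divisible multigraph on $V$ such that no edge of $L$ lies inside a fibre and the degrees of the vertices in any one fibre sum to at most $\Delta$. Suppose that some lines are declared \emph{forbidden}, with at most $\Delta$ of them through each point. Then there is a $k$-uniform hypergraph $N$, whose edges are aligned and lie on distinct lines that are not forbidden, such that $L+\partial N$ has a $K_k$-decomposition.
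\end{lemma}

\begin{proof}
We first write $L$ as a signed sum of cliques and alternating $4$-cycles on $V$ together with some new symbols. We then place the symbols in $V$ at random and apply Lemma~\ref{L:switch} to each $4$-cycle.\smallskip

\noindent\textbf{Step 1: a formal identity.} Make a list in which each $x \in V$ appears $\deg_L(x)/(k-1)$ times. Its length is $k|L|/\binom{k}{2}$, so we can cut it into $|L|/\binom{k}{2}$ sequences of length $k$. For each such sequence $(x_1,\ldots,x_k)$, which may have repeated terms, introduce new \emph{array symbols} $y_{ij}$ for $1 \leq i \leq k$ and $1 \leq j \leq k-1$. Call the sets $\{x_i,y_{i1},\ldots,y_{i,k-1}\}$ \emph{rows} and the sets $\{y_{1j},\ldots,y_{kj}\}$ \emph{columns}. Put
\[\Gamma^+=L+\sum_{\text{columns }X}K(X), \qquad \Gamma^-=\sum_{\text{rows }X}K(X).\]
Every vertex and every symbol has the same degree in $\Gamma^+$ as in $\Gamma^-$, and each of these multigraphs has $k|L|$ edges. So their edges can be partitioned into closed trails $v_1,\ldots,v_{2\ell}$ that alternate between $\Gamma^+$ and $\Gamma^-$, with $v_1v_2$ in $\Gamma^+$. No pair is an edge of both multigraphs, so $\ell \geq 2$.

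Write $[v_1,\ldots,v_{2\ell}]=\sum_{j=1}^{2\ell}(-1)^{j+1}v_jv_{j+1}$, reading subscripts cyclically. For each trail introduce new \emph{inner symbols} $u_1,\ldots,u_{2\ell}$. Then
\begin{equation}\label{E:squares}
[v_1,\ldots,v_{2\ell}]=\sum_{j=1}^{2\ell}(-1)^{j+1}[v_j,v_{j+1},u_{j+1},u_j]+\sum_{j=1}^{\ell-1}(-1)^{j}[u_j,u_{j+1},u_{2\ell-j},u_{2\ell+1-j}],
\end{equation}
because each pair on the right that contains an inner symbol occurs exactly twice, with opposite signs. Call the signed summands on the right \emph{squares}. There are at most $3k|L|$ squares in all. Summing \eqref{E:squares} over the trails gives
\begin{equation}\label{E:formal}
L=\sum_{\text{rows }X}K(X)-\sum_{\text{columns }X}K(X)+\sum_{\text{squares }\sigma}\sigma.
\end{equation}
Label the four members of each square as $a,b,a',b'$ so that the square equals $ab'+a'b-ab-a'b'$, and call $\{a,b\}$ and $\{a',b'\}$ its \emph{negative pairs}. The construction has the following properties.
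\begin{enumerate}[label=(S\arabic*),itemsep=0pt]
\item The members of a square are inner symbols, except possibly for two that are consecutive on the square and form an edge of $\Gamma^+$ or $\Gamma^-$. In particular, $\{a,a'\}$ contains an inner symbol.
\item No pair is a negative pair of two squares. Each negative pair is an edge of $\Gamma^-$ or contains an inner symbol, so it contains a symbol and is not a subset of a column. No symbol forms negative pairs with two different vertices of $V$.
\item A vertex $x \in V$ is in $2\deg_L(x)$ squares, an array symbol is in $2(k-1)$ squares, and an inner symbol is in at most four squares.
\end{enumerate}
Finally, give each square one more symbol $z$ of its own, called its \emph{apex}.\smallskip

\noindent\textbf{Step 2: placing the symbols.} The vertices of $V$ already have colours. Colour the array symbols greedily so that no colour is repeated in a row or column. Then colour each inner symbol differently from everything that shares a square with it, and each apex differently from the members of its square. At each stage at most $\max\{2k-2,12\}$ colours are excluded, so this is possible. Two members of a square now have different colours unless they form an edge of $L$.

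We make the following independent random choices, and call them the \emph{variables}. For each column, choose a uniformly random line, and place each symbol of the column at the point of its colour on that line. Place each inner symbol and each apex at a uniformly random point of its colour. Fix a representative of each fibre, and replace each symbol by the representative at its point. Different symbols may become the same vertex. However, each pair appearing in \eqref{E:formal} becomes a pair of distinct vertices, so \eqref{E:formal} becomes an identity between signed graphs on $V$. Each row becomes a $k$-set and each column becomes an aligned $k$-set.

Call a square \emph{degenerate} if the points of $a,b,a',b',z$ are affinely dependent. If two of these five are not inner symbols or apexes, then they have distinct points, since they have different colours or form an edge of $L$. Reveal these first. Each of the others is then uniform on $t$ points, and at most $p^3$ of those are in the affine span of the points revealed before it. So a square is degenerate with probability at most $5p^3/t$.\smallskip

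\noindent\textbf{Step 3: requests.} We now list the random lines that may be needed, and call them \emph{requests}. Each column requests its own line. Each square makes two \emph{basic} requests, namely the lines through its negative pairs. It also makes \emph{auxiliary} requests, as follows. For each of the pairs $\{a,a'\}$, $\{a,b\}$ and $\{a',b'\}$, let $f$ be the line through the pair and write the point of the apex as $(i_0,f(i_0)+\delta)$. The square requests $f+\phi\delta$ for each nonzero affine map $\phi:\F_p \to \F_p$. Thus a square makes fewer than $3p^2$ requests. For a nondegenerate square, these include every line that Lemma~\ref{L:switch} might use. Call two requests \emph{rivals} unless they are made by the same square. We need three facts.\smallskip

\emph{(a) Each request is uniformly distributed either over all lines, or over the lines through a vertex of $V$ belonging to the square that makes the request.}

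This is clear for columns. By (S1) and (S2), each of the three pairs above consists either of two independently placed symbols or of a symbol and a vertex $x \in V$. So $f$ is uniform over all lines in the first case, and over the lines through $x$ in the second. This deals with basic requests. The vector $\delta$ is uniform on $W$ and independent of $f$. In the first case it follows that $f+\phi\delta$ is uniform over all lines. In the second case, if $\phi$ vanishes at the colour of $x$, then $f+\phi\delta$ is uniform over the lines through $x$. Otherwise its point of that colour is uniform and is determined by $\delta$, while its slope is uniform and independent of $\delta$, so it is uniform over all lines.\smallskip

\emph{(b) Two rivals are the same line with probability at most $1/t$.}

Suppose that one of them is an auxiliary request $f+\phi\delta$. The other does not depend on the corresponding apex, and $\delta \mapsto f+\phi\delta$ is injective, so the claim follows by conditioning on the other variables. Requests by two columns are independent. For a column and a basic request, the negative pair has a member outside the column, and this member lies on the line of the column with probability $1/t$.

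It remains to consider basic requests for distinct negative pairs $e$ and $e'$. By (S2) we may assume that $e$ contains a symbol $y$ that is not in $e'$. If $y$ is in a column, then at most one member of $e'$ is in that column, and such a member has a different colour from $y$. So in every case the point of $y$ is independent of the pair of points of $e'$. It therefore lies on the line through $e'$ with probability $1/t$.\smallskip

\emph{(c) For any fixed line, the expected number of requests equal to it is at most $p^4\Delta/t$.}

We have $|L| \leq \frac12pt\Delta$, and there are at most $|L|$ columns. So there are at most $10kp^2|L| \leq 5kp^3t\Delta$ requests. Those that are uniform over all lines contribute at most $5kp^3\Delta/t$. By (S3), at most $6p^2\Delta$ requests are uniform over the lines through a given point. A line has at most $p$ points, so requests of this kind contribute at most $6p^3\Delta/t$. The claim follows because $5k+6 \leq p$.\smallskip

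\noindent\textbf{Step 4: avoiding conflicts.} We apply Lemma~\ref{L:LLL} to three kinds of bad event: a given square is degenerate, a given request is forbidden, or two given rivals are the same line. A request depends on at most three variables, and a bad event depends on at most six. By (S3), each variable affects at most $2k^2$ squares and hence at most $6k^2p^2+1 \leq p^4$ requests.

Fix a request. There are at most $t\Delta$ forbidden lines in all, so by (a) the request is forbidden with probability at most $\Delta/t$. By (c), its probabilities of coinciding with the rivals that share no variable with it sum to at most $p^4\Delta/t$. By (b), the corresponding sum for the other rivals is at most $3p^4/t$. So the bad events involving this request have total probability at most $5p^4\Delta/t$. Hence the bad events that depend on a given variable have total probability at most
\[p^4\cdot\frac{5p^4\Delta}{t}+2k^2\cdot\frac{5p^3}{t} \leq \frac{6p^8\Delta}{t} \leq \frac{6}{p^2}.\]
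As $36/p^2<\frac14$, there is a placement for which no bad event occurs.

Fix such a placement, and use Lemma~\ref{L:switch} to rewrite each square in \eqref{E:formal}. We obtain $L=\partial P-\partial N$ for $k$-uniform hypergraphs $P$ and $N$, where $N$ consists of the columns and the negative sets given by that lemma. Every edge of $N$ is aligned and lies on a requested line, which is not forbidden. Edges of $N$ coming from the same square lie on different lines by Lemma~\ref{L:switch}, and any other two lie on different lines because rivals are distinct. Since $L+\partial N=\partial P$, the proof is complete.
\end{proof}

\section{Decomposing nearly complete multigraphs}\label{S:decomp}

To apply Lemma~\ref{L:absorb} we must be able to borrow a prescribed aligned set from each line. Part (ii) of the next lemma allows this. The two possible sizes for the last part will let us handle all orders $m$.

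\begin{lemma}\label{L:cells}
Let $w \geq k^{c_0}$.
\begin{itemize}
\item[\textup{(i)}] For each $j \geq 1$, the complete multipartite graph with $k^j$ parts of size $w$ has a $K_k$-decomposition.
\item[\textup{(ii)}] Let $M$ be a complete multipartite graph with $h$ parts of size $w$ and one special part of size $w$ or $kw$. Every $k$-set whose vertices are in different parts is a block of some $K_k$-decomposition of $M$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), arrange the parts into $k$ bundles of $k^{j-1}$ parts. Use Theorem~\ref{T:TD} for the edges between bundles, and induction within each bundle.

For (ii), suppose first that the special part has size $kw$. Arrange the other parts into $k^2-1$ bundles of $k$ parts, and regard the special part as one more bundle. Use (i) with $j=2$ for the edges between bundles, and Theorem~\ref{T:TD} within each ordinary bundle. If instead the special part has size $w$, arrange the other parts into $k$ bundles of $k^2-1$ parts. Use Theorem~\ref{T:TD} for the edges between bundles, and (i) with $j=2$ for each bundle together with the special part.

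In both cases we have a decomposition in which some block meets the special part and some block misses it. By permuting the ordinary parts, and the vertices within each part, we can carry one of these two blocks to the given set.
\end{proof}

The next lemma lets us position a linear hypergraph so that few of its edges contain a missing pair.

\begin{lemma}\label{L:place}
Let $H$ be a linear hypergraph whose vertex set is partitioned into $r \geq 2$ classes of size $u$, with each edge meeting each class at most once. Let $F$ be a graph on the same vertices with maximum degree at most $\Delta$, where $\Delta \geq \log_2(ru)$ is an integer. Then there is a permutation $\theta$ of the vertices, preserving each class, such that each vertex is in at most $3r^2\Delta$ edges of $\theta(H)$ that contain an edge of $F$.
\end{lemma}

\begin{proof}
Permute each class uniformly and independently. Fix a vertex $x$ and two classes not containing it. By linearity, the edges of $H$ through $x$ induce a matching between these classes. Put $j=6\Delta$. The probability that $\theta$ maps at least $j$ edges of this matching to edges of $F$ is zero if $j>u$, and otherwise is at most
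\[\binom{u}{j}\frac{\Delta^j}{u(u-1)\cdots(u-j+1)}=\frac{\Delta^j}{j!} \leq \left(\frac{e}{6}\right)^j<2^{-6\Delta}.\]
There are at most $r^3u \leq 2^{3\Delta}$ choices of $x$ and the two classes, so some $\theta$ avoids all of these events. By linearity again, at most $\Delta$ edges of $\theta(H)$ contain an edge of $F$ incident with $\theta(x)$. So the number to be bounded is at most $\Delta+6\Delta\binom{r}{2} \leq 3r^2\Delta$.
\end{proof}

We also need to dispose of multiple edges, edges inside fibres, and a few surplus vertices.

\begin{lemma}\label{L:clean}
Let $\Delta$ be a positive integer, and let $G$ be a $K_k$-divisible multigraph of order $m \geq 10k^3\Delta$ with $\dev_1(G) \leq \Delta$. Let $F$ be a graph on $V(G)$ with maximum degree at most $\Delta$, and let $X$ be a set of at most $\Delta$ vertices. By deleting edge-disjoint copies of $K_k$ from $G$, we can obtain a graph that has no edge of $F$ and no edge meeting $X$, and in which each vertex outside $X$ is nonadjacent to at most $5k^2\Delta$ other vertices outside $X$.
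\end{lemma}

\begin{proof}
Mark each edge of $G$ whose ends are adjacent in $F$ or are joined by at least two edges. Each vertex is on at most $3\Delta$ marked edges. The unmarked edges form a graph in which each vertex is nonadjacent to at most $2\Delta$ others.

Consider the marked edges in turn. Extend each to a copy of $K_k$ by picking $k-2$ further vertices one at a time, using only unmarked edges that have not been used before, and never picking a vertex that has already been picked $3k\Delta$ times. Fewer than $\frac32k\Delta m$ picks are made in all, so the last rule excludes fewer than $m/2$ vertices. Each vertex is in at most $3\Delta+3k\Delta \leq 4k\Delta$ of the copies, so it is always joined by unused unmarked edges to all but at most $4k^2\Delta$ other vertices. As $(k-1)(4k^2\Delta+1) \leq m/2$, every pick can be made. Delete these copies.

Now consider the vertices $x \in X$ in turn. The current graph is $K_k$-divisible, so $k-1$ divides the degree of $x$. We partition the neighbourhood of $x$ into cliques of size $k-1$, and delete the copies of $K_k$ that these form with $x$. This isolates $x$ and removes at most $k-2$ further edges at each other vertex. Thus each unprocessed vertex is always nonadjacent to at most $5k^2\Delta$ other unprocessed vertices. So the neighbourhood of $x$ has size at least $m/2 \geq (k-1)(5k^2\Delta+1)$, and the required partition exists by Theorem~\ref{T:HS}.
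\end{proof}

We can now prove the case $\l=1$ of Theorem~\ref{T:decomp}.

\begin{lemma}\label{L:indexOne}
There is an absolute constant $C_1$ such that every $K_k$-divisible multigraph $G$ of order $m \geq k^{C_1}$ with $\dev_1(G) \leq m/k^{C_1}$ has a $K_k$-decomposition.
\end{lemma}

\begin{proof}
In this proof, $k^{O(1)}$ denotes a quantity bounded by a power of $k$ whose exponent is absolute and does not depend on $C_1$. We take $C_1$ to be large compared with these exponents. Let $w_0=k^{c_0}$ and $w_1=pw_0$, and let $s$ be the least power of $k$ with $s \geq 2k^2w_1^2p^{10}$. Each of $p$, $w_1$ and $s$ is $k^{O(1)}$. Put $\Delta=\lceil m/k^{C_1/2}\rceil$, so that $\sqrt{m} \leq \Delta \leq 2m/k^{C_1/2}$.\smallskip

\noindent\textbf{Fibres.} Let $t$ be the largest power of $p$ with $k^3w_0t \leq m$, and let $w=\lceil m/(k^3t)\rceil$. Then $w_0 \leq w \leq w_1$ and $t \geq m/(k^3w_1)$. Since $w \geq k^3$,
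\[(h+1)wt \leq k^3(w-1)t<m \leq k^3wt=(h+1)wt+(k-1)wt.\]
So there is a $j \in \{0,\ldots,t\}$ such that $m'=(h+1)wt+(k-1)wj$ satisfies $0 \leq m-m'<kw$. Set aside a set $X$ of $m-m'$ vertices, and let $V$ be the set of the others. Partition $V$ into $h+1$ \emph{classes}, each consisting of $t$ sets called fibres, so that $j$ fibres in the last class have size $kw$ and all other fibres have size $w$.

Apply Lemma~\ref{L:clean} to $G$ and $X$, with $F$ joining the vertices that share a fibre. This is allowed because $kw \leq \Delta$ and $m \geq 10k^3\Delta$. It now suffices to decompose a $K_k$-divisible graph $G'$ on $V$ that has no edge inside a fibre, and whose complement has maximum degree at most $5k^2\Delta$.\smallskip

\noindent\textbf{Edges between classes.} Take the geometry of Section~\ref{S:absorb} with $|W|=t$, and associate the classes with the colours. Say that two fibres in different classes \emph{clash} if some vertex of one is nonadjacent in $G'$ to some vertex of the other. Each fibre clashes with at most $5k^3w\Delta$ others. Apply Lemma~\ref{L:place} to the hypergraph of lines. It shows that we can identify the fibres with the points, respecting colours, so that each point is on at most $15p^2k^3w\Delta$ lines that contain two clashing fibres. Declare these lines forbidden.

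The \emph{cell} of a line is the complete multipartite graph whose parts are the $h+1$ fibres on the line. It has at most $k^3w$ vertices. Each pair of vertices from different classes is an edge of exactly one cell. Call a cell \emph{good} if its line is not forbidden. Good cells are subgraphs of $G'$, and they have $K_k$-decompositions by Lemma~\ref{L:cells}(ii). At each vertex, at most $k^{O(1)}\Delta$ edges to other classes lie outside the good cells.\smallskip

\noindent\textbf{Edges within classes.} Let $U$ be a class and put $u=\lceil |U|/s\rceil$. As $wt \leq |U| \leq kwt$, we have $w_0 \leq u \leq kwt/s+1$. Add fewer than $s$ dummy vertices to $U$ and divide the result into $s$ parts of size $u$. By Lemma~\ref{L:cells}(i), the complete multipartite graph with these parts has a $K_k$-decomposition. By Lemma~\ref{L:place}, we can choose it so that each vertex is in at most $15s^2k^2\Delta$ blocks containing two vertices of $U$ that are nonadjacent in $G'$. Discard these blocks, and also those containing a dummy vertex. The remaining blocks are edge-disjoint cliques of $G'$. At each vertex of $U$, the number of edges of $G'$ within $U$ that they fail to cover is at most
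\[u+k(s+15s^2k^2\Delta) \leq kwt/s+k^{O(1)}\Delta.\]

\noindent\textbf{The remaining edges.} Let $L$ be obtained from $G'$ by deleting all good cells and all the blocks just chosen within the classes. Then $L$ is $K_k$-divisible and has no edge inside a fibre. The degrees in $L$ of the vertices of a fibre sum to at most
\[kw\left(\frac{kwt}{s}+k^{O(1)}\Delta\right) \leq \frac{t}{2p^{10}}+k^{O(1)}\Delta \leq \frac{t}{p^{10}}.\]
The first inequality holds by the choice of $s$. The second holds for large $C_1$ because $t \geq m/(k^3w_1)$ and $\Delta \leq 2m/k^{C_1/2}$. For the same reason, $t/p^{10}$ is at least $1$ and is at least the number of forbidden lines through any point.

Lemma~\ref{L:absorb}, with $t/p^{10}$ in place of $\Delta$, now gives a hypergraph $N$ and a $K_k$-decomposition of $L+\partial N$. The edges of $N$ are cliques in distinct good cells. By Lemma~\ref{L:cells}(ii), each good cell still has a $K_k$-decomposition after its clique from $N$, if it has one, is removed. These decompositions, the decomposition of $L+\partial N$ and the blocks within the classes together decompose $G'$.
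\end{proof}

The following lemma adjusts divisibility. We use it here to pass to general $\l$, and again in Section~\ref{S:A}.

\begin{lemma}\label{L:trim}
Let $2 \leq \ell \leq g$ be integers such that $K_g$ is $K_\ell$-divisible. Let $G$ be a $K_\ell$-divisible multigraph of order $m$, and let $F$ be a graph on $V(G)$ with maximum degree at most $\Delta$, where $m \geq 8g(2g+\Delta)$. Then there is a linear $\ell$-uniform hypergraph $H$ on $V(G)$ such that $\partial H$ is edge-disjoint from $F$ and has maximum degree less than $2g$, and the signed graph $G-\partial H$ is $K_g$-divisible.
\end{lemma}

\begin{proof}
For each vertex $x$, choose $r_x \in \{1,\ldots,\frac{g-1}{\ell-1}\}$ with $(\ell-1)r_x \equiv \deg_G(x) \pmod{g-1}$. By adding $\frac{g-1}{\ell-1}$ to fewer than $g$ of these numbers, we can also ensure that
\[\sum_x\bigl(\deg_G(x)-(\ell-1)r_x\bigr) \equiv 0 \pmod{g(g-1)}.\]
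Both $\sum_x\deg_G(x)$ and $g(g-1)$ are multiples of $\ell(\ell-1)$, so $\ell$ divides $\sum_xr_x$. Apply Lemma~\ref{L:realise} with $\l=1$. Its hypothesis holds because $q \leq 2g+\Delta$, $r \leq 4g/\ell$ and $n^\dag \geq m/\ell$. The resulting hypergraph has the required properties.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:decomp}}}]
The case $k=2$ is trivial, so let $k \geq 3$. Take $C_0$ sufficiently large compared with $C_1$, and put $\Delta=m/k^{C_0}$. Write $G=G_1+\cdots+G_\l$ by sharing out the edges on each pair as equally as possible. Then $\dev_1(G_i) \leq \Delta$ for each $i$. Let $F$ be the graph of pairs whose multiplicity in $G$ is not $\l$. It has maximum degree at most $\Delta$, and every pair outside $F$ has multiplicity $1$ in each $G_i$.

For $1 \leq i<\l$, apply Lemma~\ref{L:trim} with $\ell=2$ and $g=k$. This gives a graph $T_i$, edge-disjoint from $F$ and of maximum degree less than $2k$, such that $G_1+\cdots+G_i-T_i$ is $K_k$-divisible. Put $T_0=T_\l=0$ and $G_i'=G_i-T_i+T_{i-1}$. Each $G_i'$ is a $K_k$-divisible multigraph with $\dev_1(G'_i) \leq \Delta+4k \leq m/k^{C_1}$, and so has a $K_k$-decomposition by Lemma~\ref{L:indexOne}. The theorem follows because $G=G_1'+\cdots+G'_\l$.
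\end{proof}

\section{Attaining \texorpdfstring{$\lfloor A^k_\l(m,n)\rfloor$}{the floor of A}}\label{S:A}

In this section and the next, $V$ is a set of $m \geq k^C$ vertices. The notation $k^{O(1)}$ now refers to absolute exponents that do not depend on $C$, and $C$ is large compared with them. So, for any $\ell$ with $2 \leq \ell \leq k^{O(1)}$, Theorem~\ref{T:decomp} gives a $K_\ell$-decomposition of each $K_\ell$-divisible multigraph $G$ on $V$ with $\dev_\l(G) \leq k^{O(1)}$.

Throughout this section we assume the hypotheses of Theorem~\ref{T:main}(i). Following \cite{CHM}, let $d \in \{0,\ldots,k-1\}$ be congruent to $\l\binom{m}{2}-\binom{k}{2}n$ modulo $k$, and define the integers
\[n_{k+1}=\tfrac{1}{k}\left(\l\tbinom{m}{2}-\tbinom{k}{2}n-d\right), \qquad n_k=n-n_{k+1}.\]
Then
\begin{equation}\label{E:countA}
\tbinom{k}{2}n_k+\tbinom{k+1}{2}n_{k+1}+d=\l\tbinom{m}{2}
\end{equation}
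and $kn_k+(k+1)n_{k+1}=A^k_\l(m,n)-\frac{d}{k}=\lfloor A^k_\l(m,n)\rfloor$. The assumed bounds on $n$ translate into
\begin{align}
n_k &\geq \tfrac{\beta m+d}{k}+2(k+1)\bigl(\tfrac{k^2}{\l}+1\bigr),\label{E:nk}\\
n_{k+1} &\geq \tfrac{\alpha m}{k+1}-\tfrac{d}{k}+2(k-1)\bigl(\tfrac{k(k-1)}{\l}+1\bigr).\label{E:nk1}
\end{align}
Let $D$ be a graph on $V$ consisting of $d$ disjoint edges. By \eqref{E:upper}, it is enough to decompose $\l K(V)-D$ into $n_k$ copies of $K_k$ and $n_{k+1}$ copies of $K_{k+1}$.

Let $g$ be the least integer with $g \geq (k+1)^{C_0}$ and $g \equiv 1 \pmod{k(k^2-1)}$. Then $7 \leq g \leq k^{O(1)}$, and by Theorem~\ref{T:decomp} the graph $K_g$ has both a $K_k$-decomposition and a $K_{k+1}$-decomposition. We first show how to lay out the edges of one size when there are not too many of them.

\begin{lemma}\label{L:few}\leavevmode
\begin{itemize}
\item[\textup{(i)}] Let $n' \leq gm$ be an integer that is at least the right side of \eqref{E:nk}. There is a $k$-uniform hypergraph $H$ with $n'$ edges such that $G=\l K(V)-D-\partial H$ is a multigraph, $\dev_\l(G) \leq k^{O(1)}$, and all degrees in $G$ are multiples of $k$.
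\item[\textup{(ii)}] Suppose that $n_{k+1} \leq gm$. There is a $(k+1)$-uniform hypergraph $H$ with $n_{k+1}$ edges such that $G=\l K(V)-D-\partial H$ is a multigraph, $\dev_\l(G) \leq k^{O(1)}$, and all degrees in $G$ are multiples of $k-1$.
\end{itemize}
\end{lemma}

\begin{proof}
In each part we apply Lemma~\ref{L:realise} with $F=D$, and $q$ and $r$ are as defined there.

(i) We have $2d \equiv \l m(m-1) \equiv -\beta m \pmod{k}$, so $m_1=n'-\frac{1}{k}(\beta m+2d)$ is an integer, and it is positive by hypothesis. Choose nonnegative integers $(j_x)_{x \in V}$, as equal as possible, with sum $m_1$. Put $r_x=\beta+\deg_D(x)+kj_x$. These numbers sum to $kn'$, and both $q$ and $r$ are $k^{O(1)}$. If $\beta \geq 1$ or $m_1>m$, then $n' \geq m/k \geq 2qr$. Otherwise $r \leq k+1$ and $q \leq \frac{k^2}{\l}+1$, and $n' \geq 2qr$ by hypothesis. So there is a suitable $H$ with degrees $r_x$. The degree of $x$ in $G$ is $\l(m-1)-\deg_D(x)-(k-1)r_x$, which is a multiple of $k$.

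(ii) Doubling \eqref{E:countA} and reducing modulo $k-1$ shows that
\[m_1=\tfrac{1}{k-1}\bigl((k+1)n_{k+1}-\alpha m+2d\bigr)\]
is an integer. By \eqref{E:nk1}, $m_1 \geq 2(k+1)>2d$. Choose nonnegative integers $(j_x)_{x \in V}$, as equal as possible, with sum $m_1$ and with $j_x \geq 1$ whenever $\deg_D(x)=1$. Put $r_x=\alpha-\deg_D(x)+(k-1)j_x$. These numbers are nonnegative and sum to $(k+1)n_{k+1}$, and again $q$ and $r$ are $k^{O(1)}$. If $\alpha \geq 1$ or $m_1>m$, then $n_{k+1} \geq \frac{m-2k}{k+1} \geq 2qr$. Otherwise $r \leq k-1$ and $q \leq \frac{k(k-1)}{\l}+1$. Then \eqref{E:nk1} gives $n_{k+1}>2qr-1$, and hence $n_{k+1} \geq 2qr$. So there is a suitable $H$ with degrees $r_x$. The degree of $x$ in $G$ is $\l(m-1)-\deg_D(x)-kr_x$, which is a multiple of $k-1$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:main}(i)}}]
We consider three cases.\smallskip

\noindent\textbf{Case 1.} Suppose that $n_k \leq gm$. Apply Lemma~\ref{L:few}(i) with $n'=n_k$. By \eqref{E:countA}, $G$ has $\binom{k+1}{2}n_{k+1}$ edges, so it is $K_{k+1}$-divisible. Theorem~\ref{T:decomp} decomposes it into the required $n_{k+1}$ copies of $K_{k+1}$.\smallskip

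\noindent\textbf{Case 2.} Suppose that $n_{k+1} \leq gm$. The multigraph $G$ from Lemma~\ref{L:few}(ii) has $\binom{k}{2}n_k$ edges and is $K_k$-divisible, so Theorem~\ref{T:decomp} decomposes it into the required $n_k$ copies of $K_k$.\smallskip

\noindent\textbf{Case 3.} Suppose that $n_k$ and $n_{k+1}$ both exceed $gm$. As $\binom{g}{2}/\binom{k}{2}$ is an integer less than $m$, we can choose integers $n'$ and $j \geq 0$ with
\[2m \leq n' \leq 3m \qquad\text{and}\qquad n_k=n'+j\tbinom{g}{2}/\tbinom{k}{2}.\]
Apply Lemma~\ref{L:few}(i) to obtain $H$ and $G$. By \eqref{E:countA}, $|G|=\binom{k+1}{2}n_{k+1}+j\binom{g}{2}$, and so $G$ is $K_{k+1}$-divisible. Apply Lemma~\ref{L:trim} to $G$ with $\ell=k+1$, taking $F$ to be the graph of pairs whose multiplicity in $G$ is not $\l$. We obtain a $(k+1)$-uniform hypergraph $H'$ such that $G'=G-\partial H'$ is a $K_g$-divisible multigraph with $\dev_\l(G') \leq k^{O(1)}$. By Theorem~\ref{T:decomp}, $G'$ has a $K_g$-decomposition.

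The hypergraph $H'$ has at most $gm<n_{k+1}$ edges, so this decomposition has at least $j$ blocks. Decompose $j$ of them into copies of $K_k$ and the rest into copies of $K_{k+1}$. Together with $H$ and $H'$, this decomposes $\l K(V)-D$ into $n_k$ copies of $K_k$ and some copies of $K_{k+1}$. By \eqref{E:countA}, there are $n_{k+1}$ of the latter.
\end{proof}

\section{Attaining \texorpdfstring{$\lfloor B^k_\l(m,n)\rfloor$}{the floor of B}}\label{S:B}

Here we need edges of sizes $k-1$, $k$ and $k+1$. The numbers of edges and the degree pattern below are those of \cite[Lemma~5.1]{CHM}. We verify them in full in order to show that Theorem~\ref{T:decomp} is the only step that requires $m$ to be large.

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:main}(ii)}}]
We have $1 \leq \alpha \leq k-2$, so $k \geq 3$. Write $B=B^k_\l(m,n)$ and
\[\mu=B-\tfrac{\l(m-1)-\alpha}{k-1}m=\tfrac{k+1}{k^2-1-\alpha}\left(n\tbinom{k}{2}-\l\tbinom{m}{2}+\tfrac{\alpha k}{k+1}m\right).\]
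As a function of $n$, $\mu$ is linear with slope greater than $k/2$. It equals $0$ at $n=(\l\binom{m}{2}-\frac{\alpha k}{k+1}m)/\binom{k}{2}$ and equals $m$ at $n=(\l\binom{m}{2}+(k-1-\alpha)m)/\binom{k}{2}$. Hence $m_1=\lfloor\mu\rfloor$ satisfies
\begin{equation}\label{E:m1}
2k(k-1)(k-2) \leq m_1 \leq m-2k(k+1)(k+2).
\end{equation}
Put $\tau=\mu-m_1=B-\lfloor B\rfloor$, and define the integers
\begin{align*}
n_{k-1}&=\bigl\lceil\tfrac{k-1-\alpha}{k-1}m_1\bigr\rceil, & m_2&=(k-1)n_{k-1}-(k-1-\alpha)m_1,\\
n_{k+1}&=\lfloor B\rfloor-kn+n_{k-1}, & n_k&=n-n_{k-1}-n_{k+1},
\end{align*}
and $d=\l\binom{m}{2}-\sum_{i=k-1}^{k+1}\binom{i}{2}n_i$. Then $0 \leq m_2 \leq k-2$, $\sum_in_i=n$ and $\sum_iin_i=\lfloor B\rfloor$. By \eqref{E:upper}, it suffices to find a $\l$-linear hypergraph on $V$ with $n_i$ edges of size $i$ for each $i \in \{k-1,k,k+1\}$.

The definitions of $B$ and $\mu$ give $kB+\frac{k-1-\alpha}{k-1}\mu=\l\binom{m}{2}+\binom{k+1}{2}n$. Therefore
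\[d=\l\tbinom{m}{2}+\tbinom{k+1}{2}n-n_{k-1}-k\lfloor B\rfloor=k\tau+\tfrac{(k-1-\alpha)\tau-m_2}{k-1}.\]
This integer lies strictly between $-1$ and $k+1$, so $0 \leq d \leq k$. Also,
\[\l m(m-1)-2d=\sum_ii(i-1)n_i=(k-1)\lfloor B\rfloor-(k-1)n_{k-1}+(k+1)n_{k+1}.\]
Substituting $(k-1)\lfloor B\rfloor=\l m(m-1)-\alpha m+(k-1)m_1$, we obtain
\begin{equation}\label{E:big}
(k+1)n_{k+1}=\alpha(m-m_1)+m_2-2d.
\end{equation}

By \eqref{E:m1}, we can partition $V$ into sets $V_1,V_2,V_3,V_4$ with $|V_1|=m_1$, $|V_2|=m_2$ and $|V_3|=2d$. Let $D$ be a perfect matching on $V_3$. We construct a $(k-1)$-uniform hypergraph $H_{k-1}$ and a $(k+1)$-uniform hypergraph $H_{k+1}$ with the following degrees.
\[
\begin{array}{c|cccc}
 & V_1 & V_2 & V_3 & V_4\\ \hline
H_{k-1} & k-1-\alpha & 1 & 0 & 0\\
H_{k+1} & 0 & \alpha+1 & \alpha-1 & \alpha
\end{array}
\]

For $H_{k-1}$, apply Lemma~\ref{L:realise} with $F=\l K(V_2)$. The degrees sum to $(k-1)n_{k-1}$ by the definition of $m_2$. We have $r=k-1-\alpha$ and
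\[q \leq \max\{1+(k-2)^2,\ m_2+k-2\} \leq k(k-2).\]
So \eqref{E:m1} gives $n_{k-1} \geq 2k(k-2)(k-1-\alpha) \geq 2qr$, as required.

For $H_{k+1}$, apply Lemma~\ref{L:realise} with $F=D$. The degrees sum to $(k+1)n_{k+1}$ by \eqref{E:big}. We have $r \leq \alpha+1$ and $q \leq k(\alpha+1)+1$. By \eqref{E:m1} and \eqref{E:big},
\[n_{k+1}>2\alpha k(k+2)-2 \geq 2(\alpha+1)\bigl(k(\alpha+1)+1\bigr) \geq 2qr.\]
The middle inequality is equivalent to $\alpha k(k-\alpha) \geq k+\alpha+2$, which holds because $k-\alpha \geq 2$, $\alpha \geq 1$ and $k \geq 3$.

Let $G=\l K(V)-D-\partial H_{k-1}-\partial H_{k+1}$. A pair covered by both $\partial H_{k-1}$ and $D+\partial H_{k+1}$ would lie in $V_2$, and $H_{k-1}$ covers no such pair. So $G$ is a multigraph. On $V_1$, $V_2$, $V_3$ and $V_4$ respectively, the degrees of $\l K(V)-G$ are
\[(k-2)(k-1-\alpha), \qquad k-2+k(\alpha+1), \qquad k(\alpha-1)+1, \qquad k\alpha.\]
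Each of these is at most $k^2$ and is congruent to $\alpha$ modulo $k-1$. Thus $\dev_\l(G) \leq k^2$ and all degrees in $G$ are multiples of $k-1$. By the definition of $d$, we have $|G|=\binom{k}{2}n_k$. Theorem~\ref{T:decomp} therefore gives a $K_k$-decomposition of $G$ with $n_k$ blocks. Its union with $H_{k-1}$ and $H_{k+1}$ is the required hypergraph.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Corollary~\ref{C:range}}}]
Let $c=1/C$. By \v{C}ul\'{\i}k's formula we need only consider $\l m^{2-c} \leq n<\l\binom{m}{2}$. Each such $n$ satisfies
\begin{equation}\label{E:between}
\l\tbinom{m}{2}/\tbinom{k+1}{2} \leq n<\l\tbinom{m}{2}/\tbinom{k}{2}
\end{equation}
for some $k \geq 2$ with $k(k-1)<m^c$. When $m$ is large this implies that $m \geq (k+1)^C$, so Theorem~\ref{T:main} applies to both $k$ and $k+1$. If $\beta \neq 0$, then the value of $\alpha$ associated with $k+1$ is $k-\beta$, and the interval in part (ii) for $k+1$ ends at $(\l\binom{m}{2}+\beta m)/\binom{k+1}{2}-4(k+2)(k+3)$. Hence part (i) for $k$, together with part (ii) for $k$ and $k+1$ where it applies, covers all but $O(k^2)$ of the integers in \eqref{E:between}. Summing over $k \leq m^{c/2}+1$ gives the result.
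\end{proof}

\section{Conclusion}\label{S:conc}

We have not tried to optimise the exponents, and the values of $C_0$ and $C$ given by our proofs are large. One cannot take $C_0=2$ in Corollary~\ref{C:wilson}, since there is no affine plane of order $6$. It would be interesting to know whether every exponent greater than $2$ suffices when $k$ is large, and whether Corollary~\ref{C:range} has an analogue for $n \geq m^{1+\epsilon}$ when $\l=1$.

Theorem~\ref{T:main} does not shorten the exceptional intervals of \cite{CHM}, which have length $O(k^2)$. Some exceptions are unavoidable: by \cite[Theorem~1.5]{CHM}, these intervals contain values of $n$ for which the floor of the bound is not attained, and others for which it is attained only if a suitable symmetric design exists.

Finally, Davies, Gill and Horsley \cite{DGH} ask for exact results of this type when $s>2$. To obtain them in a polynomial range, one would want a version of Theorem~\ref{T:decomp} for $s$-uniform hypergraphs, and we do not know whether one holds.

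\end{document}
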